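\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Horospheres in abelian covers]
{On closures of horospheres in abelian covers of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the closures of horospheres in abelian covers of closed, or convex
cocompact, hyperbolic manifolds of any dimension. Apart from countably many
exceptional base points, one horosphere lies in the closure of another exactly
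when their Busemann functions on the cover are ordered accordingly. We also show
that the non-horospheric limit points form a set of Hausdorff dimension zero, so
that over a closed manifold every closure has integer dimension. This extends
results of Farre, Landesberg and Minsky on infinite cyclic covers of surfaces,
and includes the higher-dimensional case which they left open.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

In \cite{hed36} Hedlund proved that every horocycle of a closed hyperbolic
surface is dense in the unit tangent bundle. Later, Eberlein \cite{ebe77} and
Dal'Bo \cite{dal00} found the criterion for a general Kleinian group $N$: a
horosphere is dense among those based at limit points precisely when its base
point lies in the horospheric limit set $L_h(N)$. An infinite regular cover of a
closed manifold always has limit points outside $L_h(N)$, namely the end points
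of distance minimising rays. The problem is to find the closures of the
horospheres based at such points.

Farre, Landesberg and Minsky \cite{flm1}, \cite{flm2} solved this problem for
$\Z$-covers of closed surfaces. The closures turn out to be fractal and to depend
delicately on the metric, yet their Hausdorff dimension is always an integer.
The proofs use the structure theory of geodesic laminations on surfaces. As
pointed out in \cite{flm2}, in higher dimensions some of these methods still
apply when the minimising lamination consists of finitely many closed geodesics,
but the case of infinite leaves remains open. For $\Z^d$-covers with $d\geq2$ we
know of no description of the closures, even for surfaces.

There is a natural candidate for the answer. A horosphere $v$ defines a Busemann
function $b_v$ on the quotient manifold, and every horosphere $w$ in its closure
satisfies $b_w\geq b_v$. Proposition~\ref{envelope} shows that, for any Kleinian
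group, this inequality correctly identifies the base points occurring in the
closure and the largest horoball at each of them. It does not decide which of the
smaller horoballs occur, and in general some of them do not
(Example~\ref{free}).

We settle this point for all abelian covers in all dimensions. Let $G$ be a
convex cocompact Kleinian group and $N$ a normal subgroup with $G/N$ abelian.
Call a horosphere \emph{periodic} if its base point is fixed by a non-trivial
element of $G$; there are only countably many such base points. We show (see
Theorem~\ref{main}) that for horospheres $v,w$ based at limit points and not both
periodic,
\[
w\in\overline{Nv}\quad\Longleftrightarrow\quad b_w\geq b_v .
\]
In the remaining case, the part of the closure over a given base point consists
of an explicit countable set and possibly a half-line (see
Theorem~\ref{periodic}). We do not give a formula for the initial point of this
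half-line.

The idea comes from Falk and Matsuzaki \cite{fm}, who proved that the Myrberg
limit set of a Kleinian group is contained in the horospheric limit set of any
non-trivial normal subgroup. They watch a ray in the \emph{base} manifold, and
each time it follows a fixed closed geodesic they apply the corresponding
conjugate of an element of $N$. This shortens the ray in the cover by a definite
amount. We apply the same operation to rays which cannot be shortened. Since
$G/N$ is abelian, a loop may be removed at one place and put back at another, and
two consecutive pieces of the ray may be exchanged. Unless the ray is asymptotic
to a closed geodesic of the base, these operations lengthen it by arbitrarily
small positive amounts.

The fact that no exchange can shorten the ray also determines the size of the
closures. We prove that the geodesics which are minimising in the cover carry no
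topological entropy, and that the complement of $L_h(N)$ in the limit set has
Hausdorff dimension zero (see Theorem~\ref{entropy}). Consequently, in an abelian
cover of a closed hyperbolic $n$-manifold, the closure of a horosphere in the
unit tangent bundle has dimension $n-1$, $n$ or $2n-1$ (see
Theorem~\ref{integer}). All results extend to virtually abelian covers on
replacing $G$ by a subgroup of finite index.

Several ingredients have predecessors. Detours were used to find points in
horocycle closures in \cite{cm10}, \cite{bel18}, and systematically, under the
name of slack, in \cite{flm2}. Exchanging pieces of minimisers is classical in
Aubry--Mather theory \cite{ban90}, \cite{mat91}. On surfaces, the vanishing of
entropy can be deduced from the theorem of Birman and Series \cite{bs85} on
simple geodesics, and Bochi and Rams \cite{br16} obtained a related result for
real $2\times2$ matrices from a cross-ratio inequality. In higher dimensions we
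need an additional second order argument.

\section{Preliminaries}

\subsection{Horospheres and limit sets}
Let $n\geq2$ and equip $\R^{n+1}$ with the form
$\ip{u}{u'}=u_0u'_0-u_1u'_1-\dots-u_nu'_n$. We write
\[
\HH^n=\{p\mid \ip pp=1,\ p_0>0\},\qquad V=\{v\mid \ip vv=0,\ v_0>0\},
\]
and fix $o\in\HH^n$. A vector $v\in V$ determines a point $[v]$ at infinity. For
$v,w\in V$ we have $\ip vw\geq0$, with equality only if $[v]=[w]$. The function
$\beta_v(p)=\log\ip pv$ is a Busemann function at $[v]$, and we identify $v$ with
the horosphere $\{\beta_v=0\}$. For $s>0$ the horosphere $e^sv$ lies inside $v$,
at distance $s$ from it. The ray from $o$ to $[v]$ is
\begin{equation}\label{ray}
\rho_v(t)=e^{-t}o+\frac{\sinh t}{\ip ov}\,v ,
\end{equation}
and $\beta_v(\rho_v(t))=\beta_v(o)-t$.

A \emph{Kleinian group} will be a torsion-free discrete subgroup $N$ of
$SO^\circ(n,1)$. Its limit set is denoted by $L(N)$, and we put $M_N=\HH^n/N$ and
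$d_N(p,q)=\inf_{h\in N}d(hp,q)$. The \emph{Busemann function of $v$ on $M_N$} is
\[
b_v(p):=\inf_{h\in N}\beta_{hv}(p)
=\beta_v(o)+\lim_{t\to\infty}\bigl(d_N(p,\rho_v(t))-t\bigr).
\]
It is either finite everywhere or identically $-\infty$, and $b_{e^sv}=b_v+s$.
The point $[v]$ belongs to the \emph{horospheric limit set} $L_h(N)$ if
$b_v=-\infty$. Equivalently, $Nv$ accumulates at $0$, or again, the
non-decreasing function $t-d_N(o,\rho_v(t))$ is unbounded. Closures
$\overline{Nv}$ are taken in $V$. The following result is contained in
\cite{dal00}; the non-arithmeticity of the length spectrum assumed there always
holds in constant curvature \cite{kim06}.

\begin{theorem}\label{dalbo}
If $N$ is non-elementary and $[v]\in L_h(N)$, then
$\overline{Nv}=\{w\in V\mid [w]\in L(N)\}$.
\end{theorem}

\subsection{The geodesic flow}
We identify $T^1\HH^n$ with the set of pairs $x=(x^-,x^+)\in V\times V$ such that
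$\ip{x^-}{x^+}=1$. The base point of $x$ is $(x^-+x^+)/\sqrt2$, and the geodesic
flow is $\phi_tx=(e^{-t}x^-,e^tx^+)$. The map $x\mapsto\sqrt2\,x^+$ is a smooth
fibration over $V$ whose fibres are the stable horospheres. Thus the closure in
$T^1M_N$ of the horosphere $v$ is the projection of the preimage of
$\overline{Nv}$. Given $x$, every $u\in\R^{n+1}$ decomposes as
\begin{equation}\label{split}
u=\ip u{x^-}\,x^++\ip u{x^+}\,x^-+u^\perp ,
\end{equation}
where $u^\perp$ lies in the negative definite space $\{x^-,x^+\}^\perp$.

\begin{lemma}\label{rankone}
Let $x_k\to x$ and $y_k\to y$ in $T^1\HH^n$, let $T_k\to\infty$, and let $g_k$ be
isometries with $g_ky_k=\phi_{T_k}x_k$. Then $e^{-T_k}g_k$ converges to the
linear map $u\mapsto\ip u{y^-}\,x^+$.
\end{lemma}

\begin{proof}
Decompose $u$ with respect to $y_k$. We have $g_ky_k^\pm=e^{\pm T_k}x_k^\pm$, and
$g_ku^\perp$ stays bounded because $g_k$ maps $\{y_k^-,y_k^+\}^\perp$
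isometrically onto $\{x_k^-,x_k^+\}^\perp$.
\end{proof}

For a loxodromic element $g$ with translation length $\ell(g)$, let $(g^-,g^+)$
denote a unit tangent vector along its axis, so that
$gg^\pm=e^{\pm\ell(g)}g^\pm$.

\begin{lemma}\label{powers}
Let $g$ be loxodromic, $r=e^{\ell(g)}$ and $u,u'\in V$. Suppose that
\[
A=\ip u{g^-}\ip{u'}{g^+}\quad\text{and}\quad B=\ip u{g^+}\ip{u'}{g^-}
\]
are both positive, and define $F(j)$ by $\ip{u'}{g^ju}=Ar^jF(j)$. Then
\[
\bigl|\sqrt{F(j)}-1\bigr|\leq\sqrt{B/A}\;r^{-j}\qquad(j\in\Z).
\]
Moreover, there are no $C,\mu>0$ such that $\ip{u'}{g^ju}=C\mu^j$ for all large
$j$.
\end{lemma}

\begin{proof}
Use \eqref{split} for $(g^-,g^+)$. Since $u$ is a null vector,
$-\ip{u^\perp}{u^\perp}=2\ip u{g^-}\ip u{g^+}$, and likewise for $u'$. The
Cauchy--Schwarz inequality gives
\[
\bigl|\ip{u'}{g^ju}-Ar^j-Br^{-j}\bigr|\leq2\sqrt{AB},
\]
which implies the first claim. The sequence $\ip{u'}{g^ju}-C\mu^j$ satisfies a
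linear recurrence whose characteristic polynomial does not vanish at $0$. If it
is zero for large $j$, it is therefore zero for all $j\in\Z$. This is impossible,
since $\ip{u'}{g^ju}\to\infty$ both as $j\to\infty$ and as $j\to-\infty$.
\end{proof}

\subsection{Convex cocompact groups}
Throughout, $G$ is a non-elementary convex cocompact Kleinian group, and
$V_G=\{v\in V\mid[v]\in L(G)\}$. If $M_G$ is closed, then $V_G=V$. The tangent
vectors of all rays $\rho_v$, $v\in V_G$, project into one compact subset of
$T^1M_G$. We write $\bar x$ for the projection of $x$ to $T^1M_G$.

Every non-trivial element of $G$ is loxodromic. We call $v$ \emph{periodic} if
the stabiliser of $[v]$ in $G$ is non-trivial, in which case it is infinite
cyclic, and \emph{aperiodic} otherwise.

The lifts to $T^1\HH^n$ of a periodic orbit $c$ of the geodesic flow are
uniformly separated. Hence, for a sufficiently small compact neighbourhood $U$ of
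$c$, every orbit segment in $U$ lifts to a segment following a single lift of
$c$. We call such a neighbourhood \emph{isolating}. An orbit which stays in $U$
for all positive (negative) times is forward (backward) asymptotic to $c$, and
$c$ is the only complete orbit in $U$.

\section{Closures and Busemann functions}

In this section $N$ is an arbitrary Kleinian group. The following proposition
describes the lower boundary of $\overline{Nv}$; compare \cite{flm1},
\cite{flm2} for $\Z$-covers.

\begin{proposition}\label{envelope}
Let $v,w\in V$ and $b_v>-\infty$.
\begin{itemize}
\item[(i)] If $w\in\overline{Nv}$, then $b_w\geq b_v$.
\item[(ii)] If $b_w\geq b_v$ and $s=\inf(b_w-b_v)$, then
$e^{-s}w\in\overline{Nv}$.
\end{itemize}
\end{proposition}

\begin{proof}
If $w\in\overline{Nv}$, then $hw\in\overline{Nv}$ for all $h\in N$. Hence
$\beta_{hw}\geq b_v$, which gives (i).

For (ii), put $p_k=\rho_w(k)$. Since $b_v(p_k)\leq\beta_w(p_k)-s$, there is
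$v_k\in Nv$ with $\beta_{v_k}(p_k)\leq\beta_w(o)-k-s+1/k$. By \eqref{ray} this
means that
\[
e^{-k}\ip o{v_k}+\frac{\sinh k}{\ip ow}\ip w{v_k}\leq e^{-k-s+1/k}\ip ow .
\]
Both terms on the left are non-negative, so
$\limsup\ip o{v_k}\leq e^{-s}\ip ow$ and $\ip w{v_k}\to0$. Also
$\ip o{v_k}\geq e^{b_v(o)}>0$. A subsequence of $(v_k)$ therefore converges to
$e^{-s'}w$ for some $s'\geq s$. By (i) we have $b_w-s'\geq b_v$, and so $s'=s$.
\end{proof}

It remains to understand when $w\in\overline{Nv}$ implies
$e^sw\in\overline{Nv}$ for $s>0$.

\section{Rearranging a geodesic ray}\label{rearrange}

From now on, $N$ is a normal subgroup of $G$ with $G/N$ abelian, and $b_v$ refers
to $N$. In particular, $N$ is non-elementary and $L(N)=L(G)$.

In this section we fix $v\in V_G$ with $b_v>-\infty$ and a sequence $v_k\in Nv$
converging to some $w\in V$. The constant sequence $v_k=v$ is the most important
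case. Let $\xi_k(t)\in T^1M_G$ be the projection of the tangent vector
$\dot\rho_{v_k}(t)$.

We say that a tuple $(x_1,\dots,x_m)$ in $T^1\HH^n$ \emph{occurs} if, for every
$\eps>0$, there are arbitrarily large $k$ and times $0=t_0<t_1<\dots<t_m$ with
\[
t_i-t_{i-1}>1/\eps,\qquad d(\xi_k(t_i),\bar x_i)<\eps\qquad(1\leq i\leq m).
\]
A non-empty set $X\subset T^1\HH^n$ is \emph{persistent} if all finite tuples of
its elements occur. The saturation of a persistent set under $G$ and the geodesic
flow is again persistent, and we always pass to it. For the constant sequence,
the preimage of the $\omega$-limit set of the projected ray is persistent.

\begin{lemma}\label{surgery}
Suppose that $(x_1,\dots,x_m)$ occurs. Let $\sigma$ be a permutation of
$\{0,\dots,m\}$ fixing $0$ and $m$, and let $g_1,\dots,g_m\in G$ satisfy
$g_1\cdots g_m\in N$. Put
\[
\lambda=\prod_{i=1}^m\ip{x^-_{\sigma(i-1)+1}}{g_ix^+_{\sigma(i)}} .
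\]
Then $\lambda w$ is a limit of vectors in $Nv$.
\end{lemma}

\begin{proof}
Along a subsequence, choose times $t_i=t_i(k)$ with $t_i-t_{i-1}\to\infty$ and
elements $\gamma_i=\gamma_i(k)$ of $G$ with
$\gamma_i^{-1}\dot\rho_{v_k}(t_i)\to x_i$. Put $t_0=0$, $\gamma_0=1$,
$z_k=\dot\rho_{v_k}(0)$ and $x_0=\lim z_k$. Cut the ray into the pieces
\[
W_i=\gamma_i^{-1}\gamma_{i+1}\quad(0\leq i<m),\qquad W_m=\gamma_m^{-1}.
\]
Since $W_0W_1\cdots W_m=1$ and $G/N$ is abelian, the element
\[
h_k=W_0\,g_1W_{\sigma(1)}\,g_2W_{\sigma(2)}\cdots g_mW_m
\]
belongs to $N$. By Lemma~\ref{rankone} and the choice of $\gamma_m$,
\[
e^{-(t_{i+1}-t_i)}W_i\to\ip{\,\cdot\,}{x_{i+1}^-}\,x_i^+\quad(0\leq i<m),
\qquad e^{t_m}W_mz_k^+\to x_m^+ .
\]
The product of the scalar factors is $1$, so $h_kz_k^+\to\lambda x_0^+$. As
$v_k=\sqrt2\ip o{v_k}z_k^+$, we conclude that $h_kv_k\to\lambda w$.
\end{proof}

For $m=1$ we have $h_k=\gamma_1g_1\gamma_1^{-1}$, and only the normality of $N$
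is used. If $x_1$ runs along the axis of $g_1^{-1}$, then
$\lambda=e^{-\ell(g_1)}$. This is the shortcut of \cite{fm}.

For a persistent set $X$, let $\Lambda(X)$ be the closure of the set of all
numbers $\lambda$ obtained in Lemma~\ref{surgery} from tuples in $X$.
Concatenating two tuples multiplies the corresponding numbers, so $\Lambda(X)$ is
a multiplicative semigroup containing $1$. Since $Nv$ does not accumulate at $0$,
it follows that
\begin{equation}\label{semigroup}
\Lambda(X)\subset[1,\infty),\qquad \Lambda(X)\,w\subset\overline{Nv}.
\end{equation}
We shall use two operations. Insertion, with $\sigma$ the identity, gives
\begin{equation}\label{insert}
\prod_{i=1}^m\ip{x^-}{g_ix^+}\in\Lambda(X)\qquad(x\in X,\ g_1\cdots g_m\in N).
\end{equation}
Exchanging $W_1$ and $W_2$, with $m=3$ and all $g_i=1$, gives
\begin{equation}\label{exchange}
\ip{x_1^-}{x_2^+}\ip{x_2^-}{x_3^+}\ip{x_3^-}{x_1^+}\in\Lambda(X)
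\qquad(x_1,x_2,x_3\in X).
\end{equation}

\begin{lemma}\label{small}
Let $X$ be persistent. Then $\Lambda(X)=[1,\infty)$ in each of the following
cases.
\begin{itemize}
\item[(a)] There is $x\in X$ such that $x^+$ is aperiodic.
\item[(b)] There are $x,y\in X$ and $g\in G\setminus\{1\}$ with $[x^+]=[g^+]$,
$[y^-]=[g^-]$, $[x^-]\neq[g^-]$ and $[y^+]\neq[g^+]$.
\end{itemize}
\end{lemma}

\begin{proof}
As $\Lambda(X)$ is a closed subsemigroup of $[1,\infty)$, it is enough to show
that $1$ is not isolated in it.

(a) The forward orbit of $\bar x$ is relatively compact. We can therefore find
$y\in T^1\HH^n$, times $s_i,T_i\to\infty$ and elements $\gamma_i,g_i\in G$ such
that
\[
x_i:=\gamma_i^{-1}\phi_{s_i}x\to y,\qquad x_i':=g_i^{-1}\phi_{T_i}x_i\to y .
\]
By Lemma~\ref{rankone}, $e^{-T_i}g_i$ converges to the rank one projection
$\ip{\,\cdot\,}{y^-}\,y^+$. Hence $g_i$ is loxodromic for large $i$, we have
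$\ell(g_i)-T_i\to0$, and we can normalise so that $g_i^\pm\to y^\pm$.

We wish to apply Lemma~\ref{powers} to $g_i$ with $u=x_i^+$ and $u'=x_i^-$. The
corresponding constants satisfy $A_i\to1$ and
\[
e^{T_i+\ell(g_i)}B_i=\ip{(x_i')^+}{g_i^+}\ip{x_i^-}{g_i^-}\to0 .
\]
To see that $B_i>0$ for large $i$, note first that $[x_i^+]\neq[g_i^+]$ by
aperiodicity. If $[x_i^-]=[g_i^-]$ for infinitely many $i$, then the elements
$\gamma_ig_i\gamma_i^{-1}$ fix $[x^-]$ and so have a common axis. This axis
passes close to $\phi_{s_i}x$, so it ends at $[x^+]$, which again contradicts
aperiodicity. Lemma~\ref{powers} now shows that $F_i(j)\to1$ as $i\to\infty$,
uniformly in $j\geq-1$.

Suppose that $\Lambda(X)$ does not meet $(1,1+\eps)$. Insert $g_i^j$ once and
$g_i^{-1}$ at $j$ other places. By \eqref{insert},
\[
\lambda_j:=\ip{x_i^-}{g_i^jx_i^+}\,\ip{x_i^-}{g_i^{-1}x_i^+}^{\,j}\in\Lambda(X)
\qquad(j\geq0).
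\]
We have $\lambda_0=1$, and for a fixed large $i$,
\[
\frac{\lambda_{j+1}}{\lambda_j}=A_i\,\frac{F_i(-1)F_i(j+1)}{F_i(j)}<1+\eps
\qquad(j\geq0).
\]
By induction, $\lambda_j=1$ for all $j\geq0$. Then $\ip{x_i^-}{g_i^jx_i^+}$ is a
geometric sequence for $j\geq0$, contrary to Lemma~\ref{powers}.

(b) After moving $x$ and $y$ by the flow, we may assume that $x^+=g^+$ and
$y^-=g^-$. Apply Lemma~\ref{powers} with $u=y^+$ and $u'=x^-$, for which $A=1$
and $B>0$. By \eqref{exchange} for the triple $(x,g^jy,x)$,
\[
F(j)=\ip{x^-}{g^jy^+}\ip{g^jy^-}{x^+}\in\Lambda(X).
\]
These numbers converge to $1$ as $j\to\infty$ and are not eventually equal to
$1$.
\end{proof}

We now look for a persistent set. Pass to a subsequence such that, for every set
$O$ in a countable basis of $T^1M_G$, the total time spent by $\xi_k$ in $O$
converges in $[0,\infty]$. Let $\Omega$ be the set of points such that this time
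tends to $\infty$ for every neighbourhood. Then $\Omega$ is compact and invariant
under the flow, and $\{x\}$ is persistent whenever $\bar x\in\Omega$. By
compactness, the time spent by $\xi_k$ outside any given neighbourhood of
$\Omega$ is bounded for large $k$. For the constant sequence, $\Omega$ is the
$\omega$-limit set of the projected ray.

\begin{proposition}\label{dichotomy}
Either $e^sw\in\overline{Nv}$ for all $s\geq0$, or $\Omega$ is a finite union of
periodic orbits.
\end{proposition}

\begin{proof}
Suppose first that some $\bar x\in\Omega$ does not lie on a periodic orbit. If
$x^+$ is aperiodic, the first alternative follows from Lemma~\ref{small}(a) and
\eqref{semigroup}. Otherwise, $\bar x$ is forward asymptotic to a periodic orbit
$c$. Take an isolating neighbourhood $U$ of $c$ with $\bar x\notin U$, and $T>0$
such that $\phi_t\bar x\in\operatorname{int}U$ for all $t\geq T$.

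For each $i$, choose $k\geq i$ and times $i<t_1<\dots<t_i$, with gaps larger than
$T+i$, at which $\xi_k$ is within $1/i$ of $\bar x$. We take these visits so
close to $\bar x$ that $\xi_k(t_j)\notin U$ and that $\xi_k$ stays in
$\operatorname{int}U$ during $[t_j+T,t_j+T+i]$. For $j<i$, let $t_j'$ be the
first time after $t_j+T$ at which $\xi_k$ meets $\partial U$. Then
$t_j+T+i<t_j'<t_{j+1}$.

Since $\partial U$ is compact, it contains a point $\bar y$ such that the number
of $j<i$ with $\xi_k(t_j')$ in any given neighbourhood of $\bar y$ is unbounded
as $i\to\infty$. Using such indices $j$, no two of them consecutive, we see that
$\{x,y\}$ is persistent. The backward orbit of $\bar y$ stays in $U$, so $\bar y$
is backward asymptotic to $c$ but does not lie on $c$. Lemma~\ref{small}(b)
applies to suitable lifts, and the first alternative holds again.

Now suppose that all orbits in $\Omega$ are periodic, and let $c$ be one of them,
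with isolating neighbourhood $U$. If other orbits in $\Omega$ came arbitrarily
close to $c$, the points at which they next meet $\partial U$ would accumulate at
a point of $\Omega\cap\partial U$ whose backward orbit stays in $U$. Such a point
is not periodic. Hence every orbit is open in $\Omega$, and there are only
finitely many.
\end{proof}

\section{The closure of an aperiodic horosphere is determined by its Busemann
function}

We can now prove the main result. Recall that $G$ is convex cocompact and that
$G/N$ is abelian.

\begin{theorem}\label{main}
Let $v,w\in V_G$, and assume that at least one of them is aperiodic. Then
$w\in\overline{Nv}$ if and only if $b_w\geq b_v$. In particular, for aperiodic
$v$,
\[
\overline{Nv}=\{w\in V_G\mid b_w\geq b_v\}.
\]
\end{theorem}

In terms of the manifold $M_N$, the inequality $b_w\geq b_v$ says that one can
follow the ray of $w$ for an arbitrarily long time and still join the ray of $v$
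without being late. In general one arrives early. For $w$ to lie in the closure,
the spare time has to be used up precisely, and the rearrangements of
Section~\ref{rearrange} allow us to do this along whichever ray is aperiodic.

\begin{proof}[Proof of Theorem~\ref{main}]
If $b_v=-\infty$, the claim is Theorem~\ref{dalbo}. Assume that $b_v>-\infty$.
The condition is necessary by Proposition~\ref{envelope}(i).

Let $u\in V_G$ be aperiodic with $b_u>-\infty$, and apply
Proposition~\ref{dichotomy} to the constant sequence $u$. The $\omega$-limit set
of a ray is connected. If it were a finite union of periodic orbits, the ray
would eventually stay in an isolating neighbourhood of one of them, and $u$ would
be periodic. Hence
\begin{equation}\label{halfline}
e^su\in\overline{Nu}\qquad(s\geq0).
\end{equation}

Now let $b_w\geq b_v$. By Proposition~\ref{envelope}(ii), we have
$w':=e^{-s}w\in\overline{Nv}$ for some $s\geq0$. If $v$ is aperiodic, then
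\eqref{halfline} gives $w\in\overline{Ne^sv}\subset\overline{Nv}$. If $w$ is
aperiodic, it gives $w\in\overline{Nw'}\subset\overline{Nv}$.
\end{proof}

Thus two aperiodic horospheres have the same closure exactly when they have the
same Busemann function.

The theorem is particularly concrete when $M_G$ is closed and $G/N\cong\Z$. The
cross-sections of $M_N$ then have bounded diameter. Hence $b_v-b_w$ is bounded
whenever $[v],[w]\notin L_h(N)$ and the two rays leave through the same end. For
aperiodic $v$, the part of $\overline{Nv}$ over each such point $[w]$ is
\[
\{e^sw\mid s\geq\sup(b_v-b_w)\}.
\]
No assumption on the dimension or on the minimising lamination is needed.

We turn to a periodic vector $v$ with $b_v>-\infty$. Let $a_0$ generate the
stabiliser of $[v]$ in $G$, with $a_0v=e^{\ell(a_0)}v$. For $a\in G\setminus\{1\}$
put
\[
\Pi_a=\lim_{m\to\infty}e^{-m\ell(a)}a^m=\ip{\,\cdot\,}{a^-}\,a^+ .
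\]
Given $j\geq0$ and $a_1,\dots,a_j\in G\setminus\{1\}$, write
$L(m)=\sum_{i=0}^jm_i\ell(a_i)$ for $m\in\Z^{j+1}$, and call $d\in\Z^{j+1}$ a
\emph{relation} if $a_0^{d_0}\cdots a_j^{d_j}\in N$. A \emph{chain} consists of
such elements $a_i$, together with $f_0,\dots,f_j\in G$ and $m\in\Z^{j+1}$,
subject to the following conditions:
\begin{itemize}
\item[(C1)] $h(m):=f_0a_1^{m_1}f_1\cdots a_j^{m_j}f_j\,a_0^{m_0}$ belongs to $N$;
\item[(C2)] there is a relation $d$ with $d_1,\dots,d_j>0$ and $L(d)=0$;
\item[(C3)] $u:=f_0\Pi_{a_1}f_1\cdots\Pi_{a_j}f_jv$ is non-zero.
\end{itemize}
The \emph{value} of the chain is $e^{L(m)}u$. The set $\mathcal C(v)$ of all
values is countable. Chains play the role of the paths in the slack graph of
\cite{flm2}.

\begin{theorem}\label{periodic}
Let $v$ be periodic with $b_v>-\infty$. Then
\[
\overline{Nv}=\mathcal C(v)\cup
\{w\mid e^sw\in\overline{Nv}\text{ for all }s\geq0\}.
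\]
In particular, the part of $\overline{Nv}$ over any base point is the union of a
countable set and at most one closed half-line.
\end{theorem}

\begin{proof}
For any choice of the $a_i$ and $f_i$ we have
\begin{equation}\label{chainlimit}
e^{-L(m)}h(m)v\to u\qquad\text{as }m_1,\dots,m_j\to\infty .
\end{equation}
So the value of a chain is the limit of the vectors $h(m+kd)v\in Nv$, and
$\mathcal C(v)\subset\overline{Nv}$.

Conversely, let $v_k\in Nv$ converge to $w$. By Proposition~\ref{dichotomy} we
may assume that $\Omega$ consists of finitely many periodic orbits, and we have
to show that $w\in\mathcal C(v)$. Choose disjoint isolating neighbourhoods of
these orbits, and smaller neighbourhoods with closures in their interiors. The
time spent by $\xi_k$ outside the smaller neighbourhoods is bounded. Hence so is
the number of passages from a smaller neighbourhood to the boundary of the larger
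one. We thus obtain times $0=t_0\leq\dots\leq t_q$, with $q$ bounded
independently of $k$, such that each interval $[t_l,t_{l+1}]$ either has bounded
length or is spent in one isolating neighbourhood, and $[t_q,\infty)$ is spent in
one isolating neighbourhood.

Choose $\gamma_l\in G$, with $\gamma_0=1$, such that $\gamma_lo$ is at bounded
distance from $\rho_{v_k}(t_l)$. For an interval of bounded length,
$\gamma_l^{-1}\gamma_{l+1}$ lies in a finite set. For any other interval it has
the form $fa^pf'$, where $f,a,f'$ lie in a finite set, $p\geq0$, and
$p\,\ell(a)=t_{l+1}-t_l+O(1)$. The point $\gamma_q^{-1}[v_k]$ also lies in a
finite set, and it belongs to $G[v]$. After passing to a subsequence, it
therefore equals $f''[v]$ for a fixed $f''\in G$, and
\[
\gamma_qf''=f_0a_1^{m_1}f_1\cdots a_j^{m_j}f_j,\qquad
t_q=\sum_{i=1}^jm_i\ell(a_i)+O(1),
\]
with fixed $a_i,f_i$ and with $m_i=m_i(k)\to\infty$.

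The Busemann function of $\gamma_qf''v$ in $\HH^n$ is bounded at
$\rho_{v_k}(t_q)$, so its value at $o$ is $t_q+O(1)$. This proves (C3). Any
element of $N$ taking $v$ to $v_k$ differs from $\gamma_qf''$ by a power of
$a_0$. Hence $v_k=h(m(k))v$ with $h(m(k))\in N$, for a suitable $m_0(k)$.

If $d$ is a relation, then $h(m(k)+d)\in N$, and by \eqref{chainlimit} we have
$h(m(k)+d)v\to e^{L(d)}w$. Since this holds for all integer multiples of $d$ and
$Nv$ does not accumulate at $0$, every relation satisfies $L(d)=0$. The
differences $m(k')-m(k)$ are relations. Consequently (C2) holds, $L(m(k))$ is
constant, and $w=e^{L(m(k))}u\in\mathcal C(v)$.
\end{proof}

The periodic case is a true exception: there are $\Z$-covers of surfaces in which
every non-dense closure is a countable union of horocycles \cite{flm2}. The next
two examples show that aperiodic points outside $L_h(N)$ exist also in dimension
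three, and that Theorem~\ref{main} fails for general regular covers.

\begin{example}
Every real homology class of a closed hyperbolic surface $\HH^2/G_0$ is carried
by a measured geodesic lamination whose leaves are minimising in the maximal
abelian cover $\HH^2/N_0$ (see \cite{mat91}, \cite{mas97}). If the class lies in
no proper rational subspace, some leaves are not asymptotic to closed geodesics.
Their end points are aperiodic and lie outside $L_h(N_0)$.

Now let $R$ be the reflection group of a right-angled dodecahedron, and $R_0$ the
subgroup generated by the reflections in the five faces adjacent to a given face.
Killing the other generators defines a retraction $r:R\to R_0$. Orthogonal
projection of the dodecahedron to the given face extends to an $r$-equivariant
$1$-Lipschitz retraction $\HH^3\to\HH^2$. Take a closed surface group $G_0<R_0$
and a Kleinian group $G<r^{-1}(G_0)$ of finite index in $R$, and put
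$N=G\cap r^{-1}(N_0)$. The above leaves are then minimising in the abelian cover
$M_N$ of the closed $3$-manifold $M_G$, and their end points remain aperiodic.
\end{example}

\begin{example}\label{free}
We use groups of the kind considered in \cite{fm}. Let $a,b,c$ be loxodromic
elements with distinct axes through $o$. For large $k$, the group
$G=\langle a^k\rangle*G_1$ with $G_1=\langle b^k,c^k\rangle$ is a Schottky group.
Let $N$ be the normal closure of $a^k$, so that $G/N\cong G_1$ is free.

Write an element of $G$ in normal form $g_0a^{kp_1}g_1\cdots a^{kp_m}g_m$ with
$g_i\in G_1$. The associated broken geodesic has long sides and angles bounded
away from zero. The element therefore moves $o$ by at least
$\sum d(o,g_io)+m(k\ell(a)-C)$, with $C$ independent of $k$. For large $k$ it
follows that
\[
d(o,hgo)\geq d(o,go)+1\qquad(h\in N\setminus\{1\},\ g\in G_1).
\]
Letting $go$ tend to $[v]\in L(G_1)$, we get $\beta_{hv}(o)\geq\beta_v(o)+1$.
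Thus $e^sv\notin\overline{Nv}$ for $0<s<1$, although all but countably many of
these base points are aperiodic.
\end{example}

\section{The Hausdorff dimension of the closures}

Let $\mathcal M\subset T^1M_G$ be the set of vectors whose geodesics have both
end points in $L(G)$ and lift to distance minimising lines in $M_N$. This set is
compact and invariant under the geodesic flow.

\begin{theorem}\label{entropy}
The geodesic flow on $\mathcal M$ has zero topological entropy, and
\[
\dim_H\bigl(L(G)\setminus L_h(N)\bigr)=0 .
\]
\end{theorem}

The proof compares two approximations to the fourth corner of a small rectangle
with stable and unstable sides. To first order, \eqref{exchange} forces the sides
to be orthogonal. To second order, it then yields a contradiction.

We work in the frame bundle $G\backslash SO^\circ(n,1)$. Fix $z\in T^1\HH^n$, and
identify $\{z^-,z^+\}^\perp$ with Euclidean space $\R^{n-1}$ by
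$u\cdot u'=-\ip u{u'}$. Let $\Phi_t$ multiply $z^\pm$ by $e^{\pm t}$ and fix
$\R^{n-1}$ pointwise. For $u\in\R^{n-1}$ define isometries $P^\pm_u$ by
\[
P_u^\pm z^\mp=z^\mp,\qquad P_u^\pm z^\pm=z^\pm+u+\tfrac12|u|^2z^\mp,\qquad
P_u^\pm u'=u'+(u\cdot u')z^\mp\quad(u'\in\R^{n-1}).
\]
A frame $\omega$ lies over the vector $\omega z$. Right multiplication by
$\Phi_t$ covers the geodesic flow, and
$P_u^\pm\Phi_t=\Phi_tP^\pm_{e^{\pm t}u}$.

Let $\nu$ be a compactly supported ergodic probability measure for $\Phi_t$ with
positive entropy. We use the standard fact that, for each sign, there is a
measurable partition subordinate to the $P^\pm$-orbits whose conditional measures
are not almost surely Dirac masses (see \cite{ly85}, \cite[Section 7]{el10}).
Choose two points $\omega$ and $\omega P_u^\pm$ independently in a random atom,
and let $\kappa^\pm$ be the law of $(\omega,u)$. Both $\omega$ and
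$\omega P^\pm_u$ have law $\nu$. The support $S^\pm\subset\R^{n-1}$ of the law of
$u$ satisfies $S^\pm=-S^\pm$ and contains a non-zero vector.

\begin{lemma}\label{rectangle}
Let $u_0\in S^+$, $s_0\in S^-$ and $\eps>0$, and put
\[
D^+=\{u\in S^+\mid|u-u_0|<\eps\},\qquad D^-=\{s\in S^-\mid|s-s_0|<\eps\}.
\]
There are arbitrarily large $t$ for which one can find a frame $\omega$ and
vectors $u,u'\in e^{-t}D^+$ and $s,s'\in D^-$ such that
\[
\omega,\quad\omega P_u^+,\quad\omega P_s^-,\quad\omega P_u^+P_{s'}^-,\quad
\omega P_s^-P_{u'}^+
\]
all belong to $\supp\nu$.
\end{lemma}

\begin{proof}
Disintegrate $\kappa^\pm$ over $\nu$ into measures $\kappa^\pm_\omega$ on
$\R^{n-1}$. Let $Y^\pm$ be the set of $\omega\in\supp\nu$ such that
\[
D^\pm(\omega):=\{u\in D^\pm\mid\omega P^\pm_u\in\supp\nu\}
\]
has positive $\kappa^\pm_\omega$-measure. Then $\nu(Y^\pm)>0$.

For every measurable set $Y$ we have
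\[
\int\bigl|1_Y(\omega\Phi_{\mp t})-1_Y(\omega P_u^\pm\Phi_{\mp t})\bigr|\,
d\kappa^\pm(\omega,u)\to0\qquad(t\to\infty).
\]
Indeed, the two frames approach each other, so this is true for a continuous
function in place of $1_Y$. Both frames have law $\nu$, so it extends to $1_Y$ by
approximation in $L^1(\nu)$.

Let $Y_t^\pm$ be the set of $\omega\in Y^\pm$ such that
\[
1_{Y^\mp}(\omega P_u^\pm\Phi_{\mp t})=1_{Y^\mp}(\omega\Phi_{\mp t})
\]
for a set of $u\in D^\pm(\omega)$ of positive $\kappa^\pm_\omega$-measure. By the
above, $\nu(Y^\pm\setminus Y^\pm_t)\to0$. On the other hand, ergodicity gives
\[
\limsup_{t\to\infty}\nu(Y^-\cap Y^+\Phi_{-t})\geq\nu(Y^-)\,\nu(Y^+)>0 .
\]
So for arbitrarily large $t$ there is $\omega\in Y_t^-$ with
$\omega\Phi_t\in Y_t^+$. The first condition provides $s\in D^-$ with
$\omega P_s^-\Phi_t\in Y^+$. The second provides $u\in e^{-t}D^+$ with
$\omega P_u^+\in Y^-$. The definition of $Y^\pm$ and the invariance of $\supp\nu$
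now provide $u'$ and $s'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{entropy}]
By the variational principle, the first claim follows if no ergodic measure $\mu$
on $\mathcal M$ has positive entropy. Suppose that $\mu$ does. The forward end
point $[v]$ of a $\mu$-generic geodesic lies outside $L_h(N)$, and the projection
of $\rho_v$ has $\omega$-limit set $\supp\mu$. Hence the preimage $X$ of
$\supp\mu$ is persistent for the constant sequence $v$. By \eqref{semigroup} and
\eqref{exchange},
\begin{equation}\label{monotone}
\ip{x_1^-}{x_2^+}\ip{x_2^-}{x_3^+}\ip{x_3^-}{x_1^+}\geq1\qquad(x_1,x_2,x_3\in X).
\end{equation}

Let $\nu$ be an ergodic lift of $\mu$ to the frame bundle; it also has positive
entropy. Lift the frame $\omega$ of Lemma~\ref{rectangle} to $SO^\circ(n,1)$, and
let $x,x_1,x_2,y_1,y_2\in X$ be the vectors under the five frames, in the order
listed there. Then
\[
x_1^-=x^-,\qquad x_2^+=x^+,\qquad y_1^+=x_1^+,\qquad y_2^-=x_2^- .
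\]
Applied to the triples $(x_2,x_1,x)$ and $(y_1,y_2,x)$, the inequality
\eqref{monotone} reduces to
\begin{equation}\label{two}
\ip{x_2^-}{x_1^+}\geq1,\qquad\ip{y_1^-}{y_2^+}\geq1 .
\end{equation}

We have $\ip{x_2^-}{x_1^+}=1-s\cdot u+\frac14|s|^2|u|^2$. Letting $t\to\infty$
and $\eps\to0$ in the first inequality of \eqref{two}, we obtain
$s_0\cdot u_0\leq0$. This holds for all $u_0\in S^+$ and $s_0\in S^-$, and these
sets are symmetric. Therefore $S^+$ is orthogonal to $S^-$.

Now take $u_0$ and $s_0$ non-zero. Since $u,u'$ are orthogonal to $s,s'$,
\begin{align*}
\omega^{-1}y_1^-&=z^-+s'+\tfrac12|s'|^2\bigl(z^++u+\tfrac12|u|^2z^-\bigr),\\
\omega^{-1}y_2^+&=z^++u'+\tfrac12|u'|^2\bigl(z^-+s+\tfrac12|s|^2z^+\bigr),
\end{align*}
and hence
\begin{align*}
\ip{y_1^-}{y_2^+}={}&\bigl(1+\tfrac14|u|^2|s'|^2\bigr)
\bigl(1+\tfrac14|u'|^2|s|^2\bigr)+\tfrac14|u'|^2|s'|^2\\
&-\tfrac12|u'|^2\,s\cdot s'-\tfrac12|s'|^2\,u\cdot u' .
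\end{align*}
As $t\to\infty$ and $\eps\to0$, it follows that
\[
e^{2t}\bigl(\ip{y_1^-}{y_2^+}-1\bigr)\to-\tfrac14|u_0|^2|s_0|^2<0 .
\]
This contradicts the second inequality of \eqref{two}, and the first claim is
proved.

For the second claim, choose $R$ such that all rays $\rho_v$, $v\in V_G$, lie
within distance $R$ of $Go$. Let $E_T$ be the set of $g\in G$ for which some lift
of an orbit segment of length $T$ in $\mathcal M$ begins within $R+1$ of $o$ and
ends within $R+1$ of $go$. Orbit segments which stay uniformly close to a given
one account for a bounded number of elements. Zero entropy therefore gives
$\#E_T\leq e^{o(T)}$.

Let $[v]\in L(G)\setminus L_h(N)$. The function $t-d_N(o,\rho_v(t))$ converges,
so the $\omega$-limit set of the projected ray lies in $\mathcal M$. Choose
$\gamma_j\in G$ with $d(\gamma_jo,\rho_v(jT))\leq R$. Then
$\gamma_j^{-1}\gamma_{j+1}\in E_T$ for all $j$ from some $j_0$ on. The point
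$[v]$ lies in the shadow from $o$ of the ball of radius $R$ about $\gamma_jo$,
which has diameter $O(e^{-jT})$. Given $j_0$ and $\gamma_{j_0}$, there are at
most $(\#E_T)^{j-j_0}$ possibilities for $\gamma_j$. Thus $L(G)\setminus L_h(N)$
is a countable union of sets of dimension at most $T^{-1}\log\#E_T$, and we let
$T\to\infty$.
\end{proof}

Combining this with the previous section, we obtain the dimension of every
closure. For $\Z$-covers of surfaces the result is due to \cite{flm2}.

\begin{theorem}\label{integer}
Let $M_N$ be an abelian cover of a closed hyperbolic $n$-manifold $M_G$, and let
$Z\subset T^1M_N$ be the closure of the horosphere $v$. Then exactly one of the
following holds:
\begin{itemize}
\item[(i)] $[v]\in L_h(N)$ and $Z=T^1M_N$, of dimension $2n-1$;
\item[(ii)] $\dim_HZ=n$;
\item[(iii)] $v$ is periodic and $Z$ is a countable union of horospheres, of
dimension $n-1$.
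\end{itemize}
\end{theorem}

\begin{proof}
If $[v]\in L_h(N)$, then (i) holds by Theorem~\ref{dalbo}. Otherwise, by
Proposition~\ref{envelope}(i), $\overline{Nv}$ lies over $L(G)\setminus L_h(N)$.
In local coordinates, $Z$ is then contained in the product of this set with
$\R^n$, so $\dim_HZ\leq n$ by Theorem~\ref{entropy}. If $\overline{Nv}$ contains
a half-line $\{e^sw\mid s\geq0\}$, equality holds. If it does not, then $v$ is
periodic by Theorem~\ref{main}, and $\overline{Nv}=\mathcal C(v)$ is countable by
Theorem~\ref{periodic}.
\end{proof}

The exchange \eqref{exchange} applies a commutator to the ray, so it is not
available for non-abelian covers. Nevertheless, we expect the second part of
Theorem~\ref{entropy} to hold more generally.

\begin{conjecture}
If $G$ is a non-elementary convex cocompact Kleinian group and $N$ is a normal
subgroup with $G/N$ nilpotent, then $\dim_H(L(G)\setminus L_h(N))=0$.
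\end{conjecture}

\begin{thebibliography}{99}

\bibitem{ban90} V. Bangert, \emph{Minimal geodesics}, Ergodic Theory Dynam.
Systems \textbf{10} (1990).

\bibitem{bel18} A. Bellis, \emph{On the links between horocyclic and geodesic
orbits on geometrically infinite surfaces}, J. \'Ec. polytech. Math. \textbf{5}
(2018).

\bibitem{bs85} J. S. Birman and C. Series, \emph{Geodesics with bounded
intersection number on surfaces are sparsely distributed}, Topology \textbf{24}
(1985).

\bibitem{br16} J. Bochi and M. Rams, \emph{The entropy of Lyapunov-optimizing
measures of some matrix cocycles}, J. Mod. Dyn. \textbf{10} (2016).

\bibitem{cm10} Y. Coud\`ene and F. Maucourant, \emph{Horocycles r\'ecurrents sur
des surfaces de volume infini}, Geom. Dedicata \textbf{149} (2010).

\bibitem{dal00} F. Dal'Bo, \emph{Topologie du feuilletage fortement stable}, Ann.
Inst. Fourier \textbf{50} (2000).

\bibitem{ebe77} P. Eberlein, \emph{Horocycle flows on certain surfaces without
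conjugate points}, Trans. Amer. Math. Soc. \textbf{233} (1977).

\bibitem{el10} M. Einsiedler and E. Lindenstrauss, \emph{Diagonal actions on
locally homogeneous spaces}, in: Homogeneous flows, moduli spaces and arithmetic,
Clay Math. Proc. \textbf{10}, Amer. Math. Soc., 2010.

\bibitem{fm} K. Falk and K. Matsuzaki, \emph{On horospheric limit sets of
Kleinian groups}, arXiv preprint, June 2018.

\bibitem{flm1} J. Farre, O. Landesberg and Y. Minsky, \emph{Minimizing
laminations in regular covers, horospherical orbit closures, and circle-valued
Lipschitz maps}, arXiv preprint, 2023.

\bibitem{flm2} J. Farre, O. Landesberg and Y. Minsky, \emph{Classification of
horocycle orbit closures in $\Z$-covers}, arXiv:2409.10004.

\bibitem{hed36} G. A. Hedlund, \emph{Fuchsian groups and transitive horocycles},
Duke Math. J. \textbf{2} (1936).

\bibitem{kim06} I. Kim, \emph{Length spectrum in rank one symmetric space is not
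arithmetic}, Proc. Amer. Math. Soc. \textbf{134} (2006).

\bibitem{ly85} F. Ledrappier and L.-S. Young, \emph{The metric entropy of
diffeomorphisms, Part I}, Ann. of Math. \textbf{122} (1985).

\bibitem{mas97} D. Massart, \emph{Stable norms of surfaces: local structure of
the unit ball at rational directions}, Geom. Funct. Anal. \textbf{7} (1997).

\bibitem{mat91} J. N. Mather, \emph{Action minimizing invariant measures for
positive definite Lagrangian systems}, Math. Z. \textbf{207} (1991).

\end{thebibliography}

\end{document}
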